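\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{Defi}{Definition}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oka}{{\rm Oka}}
\begin{document}
\title{The Oka property and Kobayashi's conjecture for\\
Calabi-Yau hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
The Kobayashi-Eisenman pseudovolume form $\Psi_X$ of an
$n$-dimensional complex manifold $X$ vanishes at a point $x$ when the
holomorphic maps from the unit polydisk of $\C^n$ to $X$ which send
$0$ to $x$ have unbounded Jacobian at $0$. It is generically positive
if $X$ is of general type \cite{KO}, and Kobayashi \cite{Kob}
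conjectured the converse for projective manifolds. This is true for
surfaces \cite{GG}, \cite{MM}. Wu and Zhou \cite{WZ} recently found
counterexamples among blow-ups of abelian varieties. These leave
intact the birational form of the conjecture
\cite[Conjecture 1]{V1}: if $X$ is not of general type, the
meromorphic version $\widetilde\Psi_X\leq\Psi_X$ should vanish on a
dense Zariski open set.

The central case is that of a trivial canonical bundle, and the basic
examples are the hypersurfaces of degree $n+2$ in $\PP^{n+1}$. For
these, among others, Voisin \cite{V1} proved the vanishing of a
smaller form $\Phi_X\leq\Psi_X$, defined by means of
$K$-correspondences. We prove the conjecture itself, in a much
stronger form, for the general hypersurface of large dimension.

\begin{theo}\label{main}
Let $n\geq 60000$. The smooth hypersurfaces $X\subset\PP^{n+1}$ of
degree $n+2$ in a nonempty Zariski open set are Oka manifolds. In
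particular, for every $x\in X$ there is a holomorphic map
$\C^n\rightarrow X$ which sends $0$ to $x$ and is unramified at $0$,
and $\Psi_X=\widetilde\Psi_X=0$ everywhere.
\end{theo}

The bound on $n$ is not optimized. Our method does not reach small
dimensions, nor every smooth hypersurface.

The closest earlier results are the following. Buzzard and Lu
\cite{BL} showed that elliptic and Kummer $K3$ surfaces are dominable
by $\C^2$, and all $K3$ surfaces are shown to be Oka in \cite{OAI}.
Xie and Zhao \cite{XZ} proved the Oka property for smooth
hypersurfaces of multidegree $(2,\ldots,2)$ in $(\PP^1)^{n+1}$. An,
Du, Guo, Wang and Xie proved it for rationally connected manifolds
\cite{A1} and for the Calabi-Yau threefolds of Schoen and
Gross-Popescu \cite{A2}. These higher dimensional Calabi-Yau examples
are fibered by elliptic curves or abelian surfaces. By contrast, a
very general Calabi-Yau hypersurface is not swept out by abelian
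varieties of dimension at least $2$ \cite{V2}, and for $n\geq3$ it is
not known to be swept out by elliptic curves.

Our substitute is a family of elliptic curves which exists to
arbitrarily high finite order. We blow up $X$ near a point through
which pass $51$ lines in special position. In the limit the lines form
a graph with cycles, and each non-backtracking loop in this graph has
a formal holonomy. The main point, proved in section 2, is that for
every $N$ some loop has trivial holonomy to order $N$. In section 3 we
attach the resulting approximate elliptic curves to a rational curve,
and obtain actual entire curves which deform like very free rational
curves. They fill an Oka open subset of $X$.

Section 1 explains how to pass from such open sets to the whole
hypersurface. It rests on the local characterization of Oka manifolds
given in \cite{A1}. Section 4 shows that the required curves exist on
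a general hypersurface, and section 5 contains a few remarks and
questions.

\section{Oka open sets}
A complex manifold $Y$ is {\it Oka} if every holomorphic map to $Y$
from a neighbourhood of a compact convex set in some $\C^m$ is a
uniform limit on this set of holomorphic maps $\C^m\rightarrow Y$ (see
\cite{Fo}). We write $\Delta_r\subset\C$ for the disk of radius $r$.
We shall use the following result \cite[Theorems 1.3 and 1.4]{A1}.

\begin{theo}\label{lap}
For a complex manifold $Y$ of dimension $n$, the following are
equivalent.
\begin{enumerate}
\item $Y$ is Oka.
\item For every $y\in Y$ there is a holomorphic map
$\C^n\rightarrow Y$ sending $0$ to $y$ and unramified at $0$.
\item\label{three} For every $y\in Y$ there are a neighbourhood $B$ of
$y$, a number $r>0$, radii $R_\nu\rightarrow\infty$ and holomorphic
maps
$$h_{i,\nu}:B\times\Delta_{R_\nu}\rightarrow Y,\quad
h_{i,\nu}(y',0)=y',\quad 1\leq i\leq n,$$
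converging locally uniformly on $B\times\Delta_r$ to maps $h_i$ such
that the vectors $\partial_th_i(y,0)$ form a basis of $T_yY$.
\end{enumerate}
\end{theo}

\begin{Defi}
For a complex manifold $X$, we denote by $X^\Oka$ the union of its Oka
open subsets.
\end{Defi}
By theorem \ref{lap}, $X^\Oka$ is itself Oka. The next lemma is a form
of the propagation along disks used in \cite{OAI} and \cite{A1}. We
give the proof in the form we need.

\begin{lemm}\label{disk}
A holomorphic disk in $X$ whose boundary lies in $X^\Oka$ is contained
in $X^\Oka$.
\end{lemm}
{\bf Proof.} Put $U=X^\Oka$. Let $D\subset D'$ be closed rectangles in
$\C$ with parallel sides, let $P$ be a closed polydisk, and let
$\varphi$ be a holomorphic map from a neighbourhood of $D\times P$ to
$X$, with $\varphi(\partial D\times P)\subset U$. We claim that
$\varphi$ is a uniform limit on $D\times P$ of maps $\varphi'$ which
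are holomorphic near $D'\times P$ and satisfy
$\varphi'(\partial D'\times P)\subset U$.

We may assume that $D'$ is obtained by pushing out one side of $D$.
Since the graph of $\varphi$ has a Stein neighbourhood, we can write
$\varphi(t,p)=\Phi(t,p,0)$, where $\Phi$ is holomorphic and each
$\Phi(t,p,\cdot)$ is a chart of $X$ defined on a small ball of $\C^n$.
Cover $D'$ by two open rectangles $A$ and $B$, where $A$ is slightly
larger than $D$ and $A\cap B$ is a thin neighbourhood of the given
side. Over $A\cap B$ the map $\Phi$ takes its values in $U$, after
shrinking the ball, so it can be approximated there by an entire map
$\Phi'$ to $U$. Then
$$\Phi'(t,p,v)=\Phi(t,p,v+c(t,p,v)),\quad t\in A\cap B,$$
with $c$ arbitrarily small on a slightly smaller ball. The
Cauchy-Green operator gives a bounded linear solution of the additive
Cousin problem for $(A,B)$, holomorphic in $p$. By the contraction
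principle, the equation $a-b=c(t,p,b)$ therefore has small holomorphic
solutions $a$ over $A$ and $b$ over $B$ (cf
\cite[Lemmas 2.3--2.5]{A1}). The maps $\Phi(t,p,a)$ and $\Phi'(t,p,b)$
glue to the required $\varphi'$.

Let now $\widehat U$ be the union of the images of all holomorphic
maps $\varphi:D\rightarrow X$, with $D$ a closed rectangle and
$\varphi(\partial D)\subset U$. By the Riemann mapping theorem it
contains the disk of the statement. With $\Phi$ as above, consider for
small fixed $v$ the family $\Phi(t,p+(t-t_0)v)$, where $t_0$ is
interior to $D$ and $p\in\C^n$ is small. It shows that $\widehat U$ is
open, and its velocities at $(t_0,0)$ span the tangent space as $v$
varies. By the claim, it is approximated by families on arbitrarily
large rectangles, and these take their values in $\widehat U$. After
reparametrizing them by their value at $t_0$, we get condition
\ref{three} of theorem \ref{lap} for $\widehat U$. So $\widehat U$ is
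Oka, and $\widehat U\subset U$.
\cqfd

For hypersurfaces this has a strong consequence. The proof is a
closest point argument in the manner of Frankel \cite{Fr}.

\begin{prop}\label{surface}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree at least
$2$. If $X^\Oka$ contains a nonempty Zariski open subset of an
irreducible projective surface $W\subset X$, then $X$ is Oka.
\end{prop}
{\bf Proof.} Every point of $W$ is the center of a disk with boundary
in the given open subset, so $W\subset X^\Oka$ by lemma \ref{disk}.
Assume that the compact set $K=X\setminus X^\Oka$ is not empty, and
choose $x\in K$ and $w\in W$ at minimal Fubini-Study distance. If $x$
and $w$ are orthogonal, then $K$ lies in the hyperplane section
$X\cap w^\perp$, which contradicts lemma \ref{disk}.

Otherwise, take the unitary affine chart $\C^{n+1}$ centered at $x$.
It contains $w$. The translated surface $W-w$ meets the hypersurface
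$X$ in dimension at least $1$ at $0$, so there is a nonconstant germ
$\varphi:(\C,0)\rightarrow(X,0)$ with $\varphi+w\in W$. By minimality,
$|\varphi+w|\geq|w|$. The squared sine of the distance from $\varphi$
to $\varphi+w$ is
$$\frac{|w|^2(1+|\varphi|^2)-|\langle\varphi,w\rangle|^2}
{(1+|\varphi|^2)(1+|\varphi+w|^2)}\leq\frac{|w|^2}{1+|w|^2}.$$
Equality requires $\langle\varphi,w\rangle=0$ and $|\varphi+w|=|w|$,
that is $\varphi=0$. Thus for small $t\not=0$ the point $\varphi(t)$
is closer to $W$ than $x$ is, and lies in $X^\Oka$. Lemma \ref{disk}
gives $x\in X^\Oka$, a contradiction.
\cqfd

\section{Chains of rational curves and formal holonomy}
Fix an integer $N\geq2$ and a root of unity $\zeta$ such that
$\zeta^2$ has order greater than $N$. Let $\omega$ be a primitive cube
root of unity.

\subsection{Four polygons}
Let $e_1,\ldots,e_4$ be the standard basis of $\C^4$, with coordinates
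$z_1,\ldots,z_4$. An {\it edge} of direction $i$ and length
$l\in\C^*$ is a parametrized line $t\mapsto p+tle_i$. It goes from the
vertex $p$ to the vertex $p+le_i$. Its reverse, obtained by changing
$t$ to $1-t$, has length $-l$. Let $E$ be the edge from $0$ to $e_1$,
and $\overline E$ its reverse. We define three polygonal paths by
listing their intermediate edges.
$$\begin{array}{c|c|l|l}
 & & \mbox{directions} & \mbox{lengths}\\ \hline
\alpha & E\rightarrow E & 2,3,4,1,2,3,4 & 1,1,1,-1,-1,-1,-1\\
\beta & E\rightarrow E & 2,3,4,1,\ldots,1,2,3,4 &
\zeta,\underbrace{1,\ldots,1}_{10},-1,-\zeta,
\underbrace{-1,\ldots,-1}_{10}\\
\rho & E\rightarrow\overline E & 2,3,4,1,3,4,1,3,4,2 &
1,1,1,1,\omega,\omega,-1,\omega^2,\omega^2,-1
\end{array}$$
A fourth path $\rho'$, from $\overline E$ to $E$, is the image of
$\rho$ under $z\mapsto(1-z_1,z_4,z_3,z_2)$. We regard the intermediate
edges of these paths as distinct, even if some have the same support.
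Together with $E$, this makes $k=1+7+23+10+10=51$ edges. We number
them by $j=1,\ldots,k$, the first one being $E$.

A {\it path} will be a nonempty finite concatenation of
$\alpha,\beta,\rho,\rho'$ and their reverses, the last edge of each
being the first edge of the next. A {\it loop} is a path from $E$ to
$E$, and a {\it word} is a doubly infinite concatenation. The reverse
of $\gamma$ is denoted by $\overline\gamma$.

In a word, three consecutive edges have distinct directions
$i_-,i,i_+$. The pair $\{i_-,i_+\}$ depends only on the middle edge:
for $E$ it is always $\{4,2\}$. We call $i_0$ the fourth direction.
For the $j$-th edge, let $\phi_j:\C^4\rightarrow\C^2$ be the map
$(z_{i_-},z_{i_+})$ minus its value on the edge. We get an affine
embedding
$$\phi=(\phi_1,\ldots,\phi_k):\C^4\rightarrow V:=(\C^2)^k,$$
through which we view $\C^4$ as an affine subspace of $V$. We put
$$v_j=d\phi(e_i),\quad b=\phi(e_1/2),\quad v_*=d\phi(e_2+e_3+e_4),$$
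where $i$ is the direction of the $j$-th edge. The $j$-th component of
$v_j$ is $0$. Both $z_1$ and $z_1-1$ occur among the coordinates of
$\phi$, so there is a linear form $f$ on $V$ with
$f\circ\phi=z_1-1/2$. It satisfies
\begin{eqnarray}\label{f}
f(b)=f(v_*)=0,\quad f(v_1)=1.
\end{eqnarray}

\subsection{The chain associated with a word}
Let $\mathcal M$ be the total space of
$\OO(-1)^2\oplus\OO^{n-3}$ over $\PP^1$. It has two charts, with
coordinates $(x,y,a)\in\C\times\C^2\times\C^{n-3}$ and $(1/x,xy,a)$.

\begin{Defi}
A frame on an $n$-dimensional smooth germ $(X,o)$ consists of $k$
coordinate systems $(x_j,y_j,a_j)\in\C\times\C^2\times\C^{n-3}$
centered at $o$, such that $y=(y_1,\ldots,y_k):(X,o)\rightarrow V$ is
a submersion and $dy_o$ maps the $x_j$-axis onto $\C v_j$.
\end{Defi}

Given a frame, we complete $y$ to a coordinate system $(y,q)$. Let
$\mathcal X$ be a neighbourhood of $V\times0\times0$ in
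$V\times\C^{n-2k}\times\C$, with coordinates $(Y,q,\epsilon)$, and let
$$\pi:\mathcal X\rightarrow X,\quad\pi(Y,q,\epsilon)=(\epsilon Y,q).$$
This is the deformation of $X$ to the normal cone of $Q=\{y=0\}$.

Fix $j$. The submanifold $Q$ lies in $\{y_j=0\}$ and is not tangent to
the $x_j$-axis, so $a_j$ is an immersion on $Q$. After a change of the
form $(x_j-\chi(a_j),y_j,A(a_j))$, which is an automorphism of
$\mathcal M$ near its zero section, we may assume that
$a_j=(a_j',a_j'')$, that $Q=\{x_j=y_j=a_j'=0\}$, and that $a_j''=q$ on
$Q$. We include these choices in the frame. The functions
$$(x_j/\epsilon,\ y_j/\epsilon,\ a_j'/\epsilon,\ a_j'',\ \epsilon)$$
are then holomorphic coordinates on $\mathcal X$ near $V$, and they
are linear on $V$. They identify a neighbourhood of $V$ with an open
set in the first chart of $\mathcal M\times\C$. The $j$-th edge
becomes a line $\{y=0,\,a={\rm const},\,\epsilon=0\}$, whose closure
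is a smooth rational curve $C_j\subset\mathcal M\times\C$.

Given a word, take for each of its edges a neighbourhood of the
corresponding $C_j$ in $\mathcal M\times\C$. Glue consecutive ones
near their common vertex, where both are identified with $\mathcal X$.
We obtain an infinite nodal chain $Z$ of rational curves, inside a
germ of manifold $\mathcal Z$ of dimension $n+1$ on which $\epsilon$
is a submersion. A loop gives in the same way a cycle of rational
curves. We denote by $I$ the ideal of $Z$ and by $N_Z=(I/I^2)^*$ its
normal bundle.

\begin{lemm}\label{trivial}
The bundle $N_Z$ is trivial on every component of $Z$.
\end{lemm}
{\bf Proof.} Its restriction to $C_j$ is the sheaf of normal fields to
$C_j$ which may have simple poles at the two nodes $t=0,1$, in the
directions of the adjacent components. The coordinate fields
$\partial_a,\partial_\epsilon$ of $\mathcal M\times\C$, together with
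$e_{i_-}/t$ and $e_{i_+}/(1-t)$, form a basis. Indeed, the
$y$-components of $e_{i_-}$ and $e_{i_+}$ are independent, and the
fiber coordinate at infinity is $xy$.
\cqfd

Let $T\subset\mathcal X$ be the hyperplane $\{f(Y)=0\}$. By (\ref{f})
it meets $E$ transversally at $b$. We use on $T$ the $n$ coordinates
$$w=(c_2,c_3,c_4,\mu,q,\epsilon),$$
where $\mu$ is a system of $2k-4$ affine equations of $\C^4$ in $V$,
and $c_2,c_3,c_4$ are affine functions on $V$ extending
$z_2/2,\,z_3,\,z_4/2$. Put $R=\C[w]/(w)^N$. The following lemma is in
the spirit of Ueda's theory \cite{Ue}, \cite{Koi}.

\begin{lemm}\label{local}
For each occurrence of $E$ or $\overline E$ in a word, restriction to
$T$ is an isomorphism
$$H^0(Z,\OO_{\mathcal Z}/I^N)\cong R.$$
The automorphism of $R$ obtained by comparing two occurrences depends
only on the part of the word between them, extended by $N+1$ edges on
each side.
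\end{lemm}
{\bf Proof.} By lemma \ref{trivial}, the bundles
$I^m/I^{m+1}=S^mN_Z^*$ are trivial on the chain $Z$. As
$H^0(Z,\OO_Z)=\C$ and $H^1(Z,\OO_Z)=0$, the first statement follows by
induction on $N$.

For the second, take two words with the given common part. Extend the
same element of $R$ from the first occurrence in both, and consider
the difference of the extensions on the common part. Suppose it lies
in $I^m$ near a finite subchain containing the first occurrence. Its
class in $I^m/I^{m+1}$ is a section of a trivial bundle and vanishes
at one point, so it vanishes on that subchain. Hence the difference
lies in $I^{m+1}$ near the subchain obtained by removing the two end
components. We conclude by applying this $N$ times.
\cqfd

\subsection{The linear holonomy}
The function $\epsilon$ is defined on all of $\mathcal Z$, and $q$ is
defined on all of $\{\epsilon=0\}$. The functions $\mu$ are constant
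along each $v_j$, so they are affine in $y_j/\epsilon$ and
$a'_j/\epsilon$, and they are defined on all of $\{\epsilon=q=0\}$.
Thus, for a section $\nu$ of $N_Z$, the function $d\epsilon(\nu)$ is
constant. If it vanishes then $dq(\nu)$ is constant, and if this
vanishes too then $d\mu(\nu)$ is constant. If all three vanish, then
on each edge
\begin{eqnarray}\label{nu}
\nu=c_{i_0}e_{i_0}+c_{i_-}\frac{e_{i_-}}{t}+c_{i_+}\frac{e_{i_+}}{1-t}.
\end{eqnarray}
On $E$ and on $\overline E$, the three coefficients are the values of
$dc_2,dc_3,dc_4$ on $\nu(b)$.

Consider an edge of direction $i$ and length $l$, followed by one of
direction $i'$ and length $l'$. In coordinates centered at the node,
$Z$ is defined in $\C^4$ by $z_iz_{i'}$ and the two other coordinates.
Evaluating $\nu$ on these equations, we find that the coefficients
$c'$ on the second edge are
\begin{eqnarray}\label{rule}
c'_i=-\frac{l}{l'}\,c_{i'},\qquad c'_m=c_m\quad(m\not=i,i').
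\end{eqnarray}

A path $\gamma$ thus defines a linear substitution $h_0(\gamma)$ of
$c_2,c_3,c_4$, which expresses the final coefficients in terms of the
initial ones. We view it as an automorphism of $R$ fixing
$\mu,q,\epsilon$. Its matrix is monomial, and its nonzero entries lie
in the finite group generated by $-1,\zeta,\omega$. Hence the
$h_0(\gamma)$, for $\gamma$ a loop, form a finite group $G$. By
reversal, the paths from $\overline E$ to $\overline E$ give the same
group. So every element of $h_0(\rho)G$ comes from a path from $E$ to
$\overline E$.

\begin{lemm}\label{average}
For every polynomial vector field $\xi$ in the variables $w$, of
degree less than $N$, we have
$$\sum_{g\in G}g\cdot\xi=\sum_{g\in G}h_0(\rho)g\cdot\xi.$$
\end{lemm}
{\bf Proof.} By (\ref{rule}), the product of the length and the three
coefficients changes sign at each step. The paths $\alpha$ and $\rho$
have $8$ and $11$ steps, and $\overline E$ has length $-1$. So
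$h_0(\alpha)$ and $h_0(\rho)$ fix $\varpi=c_2c_3c_4$.

Along $\alpha$ and $\beta$, list the coefficients in the cyclic order
of the directions, starting with $i_+$. A step is then
$(A,B,C)\mapsto(B,C,-lA/l')$. It follows that $h_0(\alpha)$ permutes
the three axes cyclically, and that
$$h_0(\beta)={\rm diag}(\zeta^{-2},\zeta^2,1).$$
Since $\zeta^2$ has order greater than $N$, a field of degree less
than $N$ which is invariant under $h_0(\beta)$ and its conjugates is a
combination of the fields $c_i\partial_{c_i}$, $\partial_\mu$,
$\partial_q$, $\partial_\epsilon$, with coefficients polynomial in
$\varpi,\mu,q,\epsilon$. If it is also invariant under $h_0(\alpha)$,
the three fields $c_i\partial_{c_i}$ have the same coefficient. It is
then invariant under every monomial matrix fixing $\varpi$, hence
under $h_0(\rho)$. We apply this to $\sum_gg\cdot\xi$.
\cqfd

\subsection{A loop without holonomy}
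\begin{prop}\label{loop}
There is a loop such that, for every frame in dimension $n$, the
coordinates $w$ of $T$ extend to sections of $\OO_{\mathcal Z}/I^N$ on
the associated cycle $Z$. These sections generate $I/I^N$, and the
last one is $\epsilon$.
\end{prop}
A loop cannot be followed by its reverse, so the holonomies form a
priori only a semigroup. We produce inverses by averaging over a
finite group, as is done in the inverse-free versions of the
Solovay-Kitaev theorem \cite{SCHL}, \cite{BO}.

\medskip
{\bf Proof.} Fix a power $\alpha^r$ with $r\geq N$ and
$h_0(\alpha^r)=1$. Call a path {\it padded} if it begins and ends with
$\alpha^r$ or $\overline\alpha^r$. Any path can be padded without
changing $h_0$. For a padded path $\gamma$, choose a word in which
$\gamma$ is preceded and followed by padded paths. Let
$h(\gamma)\in{\rm Aut}\,R$ be the transport from the end of $\gamma$
to its beginning. By lemma \ref{local} it does not depend on the word,
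and
$$h(\gamma\gamma')=h(\gamma)h(\gamma'),\qquad
h(\overline\gamma)=h(\gamma)^{-1}.$$

Give $c,\mu,q,\epsilon$ the weights $4,5,6,7$. Quadratic monomials
have weight at least $8$. So the preceding subsection shows that
$h(\gamma)$ belongs to the group $\mathcal G$ of automorphisms of $R$
preserving the decreasing weight filtration, and that its graded part
is $h_0(\gamma)$. For $p\geq1$, let $\mathcal G^p$ be the normal
subgroup of those $h$ such that $h-1$ raises weights by at least $p$.
It is trivial for large $p$. The quotient
$\mathcal G^p/\mathcal G^{p+1}$ embeds in the additive group of
polynomial vector fields of degree less than $N$, and conjugation by
$h(\gamma)$ acts on it through $h_0(\gamma)$.

Let $S$ be the semigroup of holonomies of padded loops. We prove by
induction that its image in $\mathcal G/\mathcal G^p$ is a group. For
$p=1$ this image is $G$. Assume the statement for $p$, and let $B$ be
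the image of $S\cap\mathcal G^p$ in $\mathcal G^p/\mathcal G^{p+1}$.
It suffices to show that the semigroup $B$ is stable under
$\xi\mapsto-\xi$.

For each $g\in G$, choose padded paths $\delta_g^+$ from $E$ to $E$
and $\delta_g^-$ from $E$ to $\overline E$, with
$$h_0(\delta_g^+)=g,\qquad h_0(\delta_g^-)=h_0(\rho)g.$$
By the induction hypothesis there are padded paths $\kappa_g^\pm$,
leading back to $E$, such that
$h(\delta_g^\pm\kappa_g^\pm)\in\mathcal G^p$. Let $\eta_g^\pm\in B$ be
the classes of these holonomies. If $\xi\in B$ is the class of a
padded loop $\gamma$, the loops $\delta_g^+\gamma\kappa_g^+$ and
$\delta_g^-\overline\gamma\kappa_g^-$ have classes
$$g\cdot\xi+\eta_g^+,\qquad -h_0(\rho)g\cdot\xi+\eta_g^-.$$
Add all these classes except $\xi+\eta_1^+$. By lemma \ref{average} we
get $\eta-\xi\in B$, where $\eta\in B$ is the sum of the $\eta_g^\pm$
other than $\eta_1^+$. As $\eta$ does not depend on $\xi$, we may
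replace $\xi$ by $\xi+\eta$. This gives $-\xi\in B$.

So $S$ is a group, and some padded loop $\gamma$ has $h(\gamma)=1$.
Since $h_0$ does not depend on the frame, the same argument applies in
the product of the groups $\mathcal G$ over all frames. It gives one
loop $\gamma$ which works for all of them.

On the periodic word $\cdots\gamma\gamma\gamma\cdots$, the extensions
of $w$ given by lemma \ref{local} are periodic, by uniqueness. They
descend to the cycle. Their classes form a basis of the trivial bundle
$I/I^2$ at $b$, hence everywhere.
\cqfd

\section{Construction of entire curves}
Let $X$ be a smooth algebraic variety of dimension $n$. Let
$L\subset X$ be a smooth rational curve through $o$, with normal
bundle $N_L=\OO(-1)^2\oplus\OO^{n-3}$. We call such a curve {\it
standard}. The values at $o$ of the sections of $T_X|_L$ form a
subspace $\Pi_L\subset T_oX$ of codimension $2$.

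\begin{Defi}\label{special}
A special configuration consists of standard curves $L_1,\ldots,L_k$
through $o$ and of a surjective linear map
$(\overline y_1,\ldots,\overline y_k)=\overline y:T_oX\rightarrow V$,
such that $\ker\overline y_j=\Pi_{L_j}$ and
$\overline y(T_oL_j)=\C v_j$.
\end{Defi}

For a standard curve, the groups $H^1(L,T_L\otimes N_L^*)$ and
$H^1(L,T_X|_L\otimes S^mN_L^*)$ vanish, since all summands have degree
at least $-1$. These groups contain the obstructions to linearizing
the infinitesimal neighbourhoods of $L$. So we can identify the
neighbourhood of order $N$ of the zero section of $\mathcal M$ with
that of $L_j$, in such a way that the origin goes to $o$ and $dy$
becomes $\overline y_j$. Patching local holomorphic lifts by a
partition of unity, we extend this to a $C^\infty$ diffeomorphism
$\psi_j$ between neighbourhoods of the two curves. It is holomorphic
near the origin, and $\overline\partial\psi_j$ vanishes to order $N$
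along the zero section. The germs of the $\psi_j^{-1}$ at $o$ give a
frame.

From now on $Z\subset\mathcal Z$ is the cycle associated with this
frame and with a fixed loop as in proposition \ref{loop}. The bundle
$N_Z$ is trivial. The map $\pi$ extends to
$\mathcal Z\setminus\{\epsilon=0\}$ as a $C^\infty$ map. Near $C_j$ it
is given by
\begin{eqnarray}\label{pi}
\pi=\psi_j\circ D_\epsilon,\qquad
D_\epsilon(x,y,a',a'')=(\epsilon x,\epsilon y,\epsilon a',a'').
\end{eqnarray}
Indeed, $D_\epsilon$ is an automorphism of $\mathcal M$, and it sends
the points of a fixed compact set to within $O(|\epsilon|+|a''|)$ of
the zero section. The map $(\epsilon,\pi)$ is a local diffeomorphism
to $\C^*\times X$.

Let $g:\PP^1\rightarrow X$ be a morphism with $g(0)=o$ and
$\overline y(g'(0))=b$. Near $\tau=0$ it lifts to the holomorphic arc
$$\tilde g(\tau)=\big(y(g(\tau))/\tau,\ q(g(\tau)),\ \tau\big),$$
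which we view in $\mathcal Z$, passing through the point $b$ of the
first edge. Lift the sections $w$ to holomorphic functions near $b$,
with $w_n=\epsilon$. Let $\partial$ be a nonvanishing holomorphic
vector field annihilating them, and put
$$\ell(\tau)=\pi_*\partial_{\tilde g(\tau)}\in T_{g(\tau)}X.$$
Since $\partial$ is tangent to $E$ at $b$, we may normalize it so that
\begin{eqnarray}\label{ell}
\ell=O(\tau),\qquad dy(\ell)=\tau v_1+O(\tau^2).
\end{eqnarray}

Put $M=4n+2$, and consider the following two conditions.
\begin{enumerate}
\item[(A)] The section of $N_Z$ whose value at $b$ is $\tilde g'(0)$
smooths every node of $Z$ to first order.
\item[(B)] No nonzero section $\sigma$ of $g^*\Omega_X$, with a pole
of order at most $3$ at $0$ and no other pole, satisfies
$\sigma(\ell)=O(\tau^M)$.
\end{enumerate}
Up to a unit, $\ell$ is well defined modulo $\tau^{N-1}$. So (B) does
not depend on the lifts when $N\geq M+4$.

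\begin{theo}\label{criterion}
If $N$ is large enough in terms of $n$, conditions {\rm (A)} and
{\rm (B)} imply that $g(\PP^1)\subset X^\Oka$.
\end{theo}

This will follow from the next lemma.

\begin{lemm}\label{Y}
Assume {\rm (A)}, and that $N$ is large enough in terms of $n$. There
are a complex manifold $\mathcal Y$, a holomorphic submersion
$\tau:\mathcal Y\rightarrow\PP^1$ with a section $\Gamma$, and a
holomorphic map $\Theta:\{\tau\not=0\}\rightarrow X$ which is
\'etale on each fiber and equals $g$ on $\Gamma$, with the following
property. Every section of $N_{\Gamma/\mathcal Y}^*$, viewed through
$\Theta$ as a section $\sigma$ of $g^*\Omega_X$ away from $0$, has a
pole of order at most $3$ at $0$ and satisfies
$\sigma(\ell)=O(\tau^M)$.
\end{lemm}

{\bf Proof of theorem \ref{criterion}.} By (B), the conormal bundle of
$\Gamma$ has no nonzero section. So all summands of its normal bundle
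have degree at least $1$. By Kodaira's theorem \cite{Kod}, the
deformations of $\Gamma$ are parametrized by a manifold $B$, whose
tangent spaces are the spaces of sections of the normal bundles. After
shrinking $B$, all these curves are sections of $\tau$ with ample
normal bundle. Composing with $\Theta$, and using the coordinate
$t=1/\tau$, we obtain a holomorphic map
$$e:\C\times B\rightarrow X.$$
The sections of an ample bundle on $\PP^1$ generate its $1$-jets.
Hence $\partial_te(t,\cdot):B\rightarrow T_X$ is a submersion for
every $t$.

In particular the image $U$ of $e$ is open. Let $x=e(t_0,p)$ be one of
its points. We can choose $p_1,\ldots,p_n\in B$ such that
$e(t_0,p_i)=x$ and the velocities $\partial_te(t_0,p_i)$ are
independent. Extend $p_i$ to a local section $p_i(x')$ of
$e(t_0,\cdot)$. The maps $h_i(x',t)=e(t_0+t,p_i(x'))$ satisfy
condition \ref{three} of theorem \ref{lap} in $U$. So $U$ is Oka. It
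contains $g(\PP^1\setminus0)$, and lemma \ref{disk} gives
$o\in X^\Oka$.
\cqfd

{\bf Proof of lemma \ref{Y}.} We first compare $\mathcal Z$ with a
true family of elliptic curves. Locally, the sections $w$ come from a
regular sequence generating $I$. So they make
$(Z,\OO_{\mathcal Z}/I^N)$ a flat deformation of $Z$ over
${\rm Spec}\,R$. A cycle of rational curves has no nontrivial locally
trivial deformation. Its versal deformation is therefore given by the
charts
$$X_iY_i=t_i,\quad |X_i|,|Y_i|<2,\qquad\mbox{glued by}\quad
Y_iX_{i+1}=1,$$
where $i$ runs cyclically over the nodes (cf \cite{DM}). Our
deformation is induced from it by elements $t_i\in R$. Lift them to
polynomials $t_i(w)$. This gives a proper family $\mathcal E$ over a
neighbourhood of $0$ in $\C^n$, with central fiber $Z$, which is
isomorphic to $\mathcal Z$ modulo $(w)^N$. As $N\geq2$, comparison of
tangent spaces shows that $\mathcal E$ is smooth along $Z$.

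This isomorphism lifts locally to biholomorphisms commuting with
$\epsilon=w_n$, and two lifts agree modulo $(w)^N$. Patch them by a
partition of unity, taking centers of mass in the fibers of
$\epsilon$. We get a $C^\infty$ diffeomorphism
$\theta:\mathcal E\rightarrow\mathcal Z$, defined near $Z$, which
commutes with $\epsilon$ and is holomorphic near $b$. Its difference
with each local lift, and the derivatives of this difference up to
order $3$, are $O(|w|^{N-3})$.

If all $t_i(w)$ are nonzero, the fiber $\mathcal E_w$ is the elliptic
curve $\C^*/(\prod t_i)^{\mathbb Z}$. We denote by $[s,w]$ its point
$X_0=e^s$, where $s\in\C$. Choose the numbering so that $X_0$ is a
coordinate on the component containing $b$. Near $b$, the functions
$s=\log X_0$ and $w$ are coordinates on $\mathcal E$. In these
coordinates, write $\theta^{-1}\tilde g(\tau)=(s(\tau),w(\tau))$. Then
$w(0)=0$ and $w_n(\tau)=\tau$, and (A) says that each $t_i(w(\tau))$
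has a simple zero at $0$.

For small $r$, for $0<|\tau|<r$ and for
$u=(u_0,\ldots,u_{n-1})\in\Delta_1^n$, we set
$$\Upsilon(\tau,u)=\big[\,s(\tau)+\tau^{-M}u_0,\ \
w(\tau)+\tau^2(u_1,\ldots,u_{n-1},0)\,\big],\qquad
\Theta=\pi\circ\theta\circ\Upsilon.$$
On the image of $\Upsilon$ we have $\epsilon=\tau$, and $|w|$ and all
$|t_i|$ are comparable to $|\tau|$. The map $(\tau,\Theta)$ is a local
diffeomorphism to $\C^*\times X$, and $\Theta(\tau,0)=g(\tau)$. Let
$J$ be the complex structure pulled back by this map, and $J_0$ the
standard one. We claim that
\begin{eqnarray}\label{J}
J-J_0\ \mbox{and its derivatives of order at most $2$ are}\
O(|\tau|^{N-C}),
\end{eqnarray}
where the exponent $C$ depends only on $n$. The implied constants may
depend on all the data.

To see this, we estimate $\Upsilon$. A point $[s,w]$ lies in the part
$|X_i|,|Y_i|\leq1$ of some chart. There $X_i$ is the product of $e^s$
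and of at most $1+|s|$ factors $t_m^{\pm1}$. Here
$|s|=O(|\tau|^{-M})$. If $(\tau,u)$ moves in a polydisk of radius
$c|\tau|^{M+1}$, then $s$ changes by $O(c)$ and each $\log t_m$ by
$O(c|\tau|^M)$. So for a small constant $c$, the image of this
polydisk stays in the part $|X_i|,|Y_i|\leq3/2$ of the same chart. By
Cauchy's inequalities, the derivatives of $\Upsilon$ of order at most
$3$ are $O(|\tau|^{-3(M+1)})$. Moreover, the form
$ds\wedge dw_1\wedge\ldots\wedge dw_n$ extends to a nowhere vanishing
form on $\mathcal E$, and with respect to it the Jacobian of
$\Upsilon$ is $\pm\tau^{2(n-1)-M}$. Hence $(d\Upsilon)^{-1}$ is also
bounded by a power of $1/|\tau|$ whose exponent depends only on $n$.

Bounds of the same kind hold for the explicit biholomorphism
$(D_\epsilon,\epsilon)$ in (\ref{pi}). The remaining maps $\theta$ and
$\psi_j$ are fixed diffeomorphisms. At the points where we use them,
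they change the complex structure by $O(|\tau|^{N-3})$ in $C^2$ norm.
For $\psi_j$, this is because $\epsilon$ and $a''$ belong to $I$, and
so are $O(|\tau|)$. The chain rule now gives (\ref{J}).

Take $N\geq\max(C+3,M+4)$. Then $J$ extends to a $C^2$ almost complex
structure on $\Delta_r\times\Delta_1^n$, equal to $J_0$ along
$\tau=0$. Its Nijenhuis tensor vanishes by continuity. By the
Newlander-Nirenberg theorem, which holds in this regularity
\cite{NW}, $J$ defines a complex manifold. By continuity again, $\tau$
is a holomorphic submersion on it and $\{u=0\}$ is a holomorphic
section.

Over a compact annulus in $\Delta_r\setminus0$, the map
$(\tau,\Theta)$ identifies a neighbourhood of this section
biholomorphically with a neighbourhood of the graph of $g$. We glue a
thin neighbourhood of $\{u=0\}$ over the inner disk to a thin
neighbourhood of the graph of $g$ in $\PP^1\times X$ over the outer
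disk. This gives $\mathcal Y$ and $\Gamma$, and $\Theta$ extends as
the projection to $X$.

Since $\theta$ and $\pi$ are holomorphic near $b$, we have $J=J_0$
near every point $(\tau,0)$ with $\tau\not=0$. The fields
$\partial_{u_i}$ thus form a continuous basis of the normal bundle of
$\Gamma$ near $0$, which is holomorphic for $\tau\not=0$, hence also
at $0$. Use $(s,w)$ as coordinates on $\mathcal Z$ near $b$, through
$\theta$. Then $\Theta$ sends this basis to
$$\tau^{-M}\pi_*\partial_s,\quad\tau^2\pi_*\partial_{w_1},\ \ldots,\
\tau^2\pi_*\partial_{w_{n-1}},$$
and $\pi_*\partial_s$ equals $\ell$ up to a unit. The fields
$\partial_s,\partial_{w_1},\ldots,\partial_{w_{n-1}}$ span the tangent
spaces to the fibers of $\epsilon$. As
$\pi(Y,q,\epsilon)=(\epsilon Y,q)$, their images generate a sheaf
containing $\tau\,g^*T_X$. So near $0$ the normal sheaf of $\Gamma$
contains $\tau^3g^*T_X$ and $\tau^{-M}\ell$, which is the last
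assertion of the lemma.
\cqfd

\section{Calabi-Yau hypersurfaces}
Let $n\geq60000$ and $d=n+2$. Fix $N$ as in theorem \ref{criterion},
and then $\zeta$ and the loop of proposition \ref{loop}. We work in an
affine chart $\C^{n+1}\subset\PP^{n+1}$. For a polynomial $F$ of
degree at most $d$, we write $X_F$ for the corresponding projective
hypersurface of degree $d$.

Let $\mathcal I^+$ be the algebraic variety parametrizing the
following data:
\begin{itemize}
\item a polynomial $F$ and a point $o\in X_F\cap\C^{n+1}$;
\item vectors $\tilde v_1,\ldots,\tilde v_k$ at $o$ which span
standard lines $L_j$ in the smooth locus of $X_F$;
\item a surjection $\overline y:T_oX_F\rightarrow V$ with
$\ker\overline y_j=\Pi_{L_j}$;
\item a morphism $g$ of degree $4$ from $\PP^1$ to the smooth locus of
$X_F$, with $g(0)=o$.
\end{itemize}
Let $\mathcal I\subset\mathcal I^+$ be defined by the equations
\begin{eqnarray}\label{equations}
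\overline y_i(\tilde v_j)=(v_j)_i\quad(i\not=j),\qquad
\overline y(g'(0))=b.
\end{eqnarray}
A point of $\mathcal I$ gives a special configuration and a curve $g$
as in section 3. We say that it is {\it good} if (A) and (B) hold for
some choice of the frame. We say that it is {\it regular} if the
projection to $F$ is smooth at this point, and the map $o$ has rank at
least $2$ there on the fiber.

\begin{prop}\label{exist}
The points of $\mathcal I$ which are good and regular form a nonempty
Zariski open set.
\end{prop}

{\bf Proof of theorem \ref{main}.} The projection to $F$ is smooth on
this open set, so its image is Zariski open and nonempty. Let $X=X_F$
be a smooth hypersurface in this image. The corresponding points $o$
form a constructible subset of $X$ of dimension at least $2$, and they
lie in $X^\Oka$ by theorem \ref{criterion}. By proposition
\ref{surface}, $X$ is Oka. Theorem \ref{lap} gives the maps
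$\C^n\rightarrow X$, and composing them with homotheties shows that
$\Psi_X=0$.
\cqfd

{\bf Proof of proposition \ref{exist}.} Regularity is an open
condition. Let us check that goodness is open. The obstruction groups
used after definition \ref{special} vanish. By cohomology and base
change, any choice of finite order linearizations at a point of
$\mathcal I$ extends algebraically to a Zariski neighbourhood. So do
the finite jets of the auxiliary coordinates of the frame. Modulo
$(q,\epsilon)^N\subset I^N$, the changes of coordinates defining
$\mathcal Z$ are polynomial, and depend only on the $N$-jet of the
frame. Thus the schemes $(Z,\OO_{\mathcal Z}/I^N)$ form an algebraic
family. The sections $w$ are the unique solutions of linear equations,
so they vary algebraically, and so does $\ell$ modulo $\tau^{N-1}$.
Now (A) is the nonvanishing of finitely many regular functions. By
(\ref{ell}), condition (B) is the vanishing of $H^0$ for a family of
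vector bundles on $\PP^1$. Both are open.

It is therefore enough to find an irreducible family in $\mathcal I$
which contains a good point and a regular point. Put
$m=\lceil4(d-1)/5\rceil$. Among the coordinates of $\C^{n+1}$ we
single out
$$x_0;\quad x_1,\ldots,x_k;\quad p_1,\ldots,p_4;\quad\eta\in V;\quad
r_1,\ldots,r_m;\quad s_\nu,\ s'_\nu,$$
and two further {\it spare} coordinates. Here $\nu=(i,j,\iota)$ runs
over the $5100$ triples with $1\leq i\not=j\leq k$ and
$\iota\in\{1,2\}$. This uses $10360+m$ coordinates, which is at most
$n+1$.

Let $o$ be the origin, $\tilde v_j=\partial_{x_j}$, and $L_j$ the
$x_j$-axis. Let $\Lambda\cong\PP^4$ be the span of the $p$-axes. For
$\kappa\in\C$, let $g_\kappa:\PP^1\rightarrow\Lambda$ be the curve
$p=(\tau,\kappa\tau^2,\tau^3,\tau^4)$. Put
$$\overline y=\eta+\sum_{j=1}^kx_jv_j+p_1b+p_2v_*:
\C^{n+1}\rightarrow V.$$
The equations (\ref{equations}) hold, and
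$\overline y_j=(\overline y_{j,1},\overline y_{j,2})$ does not involve
$x_j$.

For each $j$, we form a list $\lambda_{j,0},\ldots,\lambda_{j,d-1}$ of
linear forms. It consists of two zeros and of the $n$ coordinates
other than $x_j$, with $\overline y_{j,1},\overline y_{j,2}$ in place
of $\eta_{j,1},\eta_{j,2}$. We order it so that it begins with
$$x_0,\ r_1,\ 0,\ \overline y_{j,1},\ 0,\ \overline y_{j,2},$$
and so that each $s_\nu$ comes immediately after $s'_\nu$. Its nonzero
members are a basis of the linear forms vanishing on $L_j$. Put
$$H=x_0+\sum_{j=1}^k\sum_{e=1}^{d-1}x_j^e\lambda_{j,e}.$$
Then $H\equiv x_0$ modulo $I_\Lambda^2$, and
$H\equiv\sum_{e\geq0}x_j^e\lambda_{j,e}$ modulo $I_{L_j}^2$. Let
$\mathcal A$ be the affine space of polynomials $F$ of degree at most
$d$ such that $F-H$ lies in $I_\Lambda$ and in each $I_{L_j}^2$.

For $F\in\mathcal A$, the hypersurface $X_F$ contains all the curves
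$g_\kappa$. It is smooth along $L_j$, because $\lambda_{j,0}$ and
$\lambda_{j,d-1}$ are nonzero. The normal fields of $L_j$ in $X_F$ are
the fields $\xi+x_j\xi'$, with $\xi,\xi'\in\C^{n+1}/\C\tilde v_j$,
such that
\begin{eqnarray}\label{normal}
\lambda_{j,e}(\xi)+\lambda_{j,e-1}(\xi')=0,\quad0\leq e\leq d,
\end{eqnarray}
where $\lambda_{j,-1}=\lambda_{j,d}=0$. The equations for $e=0,3,5$
say that $x_0(\xi)=0$ and $\overline y_j(\xi)=0$. The others determine
$\xi'$ from $\xi$. So $N_{L_j}$ has $n-3$ independent sections, and no
nonzero section vanishing at $o$. As it has rank $n-1$ and degree
$-2$, the line $L_j$ is standard, and $\Pi_{L_j}$ is the kernel of
$\overline y_j$ on $T_oX_F$.

Thus the pairs $(F,\kappa)\in\mathcal A\times\C$ such that $X_F$ is
smooth along $g_\kappa$ form an irreducible family in $\mathcal I$.
The next two lemmas conclude the proof.
\cqfd

\begin{lemm}
For $F=H+p_4^{d-1}f(\overline y)$ and general $\kappa$, the point
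$(F,\kappa)$ is good.
\end{lemm}
{\bf Proof.} By (\ref{f}), the form $f(\overline y)$ vanishes on
$\Lambda$, so $F\in\mathcal A$. Along $g=g_\kappa$ we have
$$dF=dx_0+\tau^{4(d-1)}df(\overline y).$$
Hence $X=X_F$ is smooth along $g$, including at $\tau=\infty$. Its
tangent space there contains that of
$\Lambda'=\{x_0=f(\overline y)=0\}\cong\PP^{n-1}$. Since $g^*T_X$ has
degree $0$, we get an exact sequence
$$0\rightarrow\OO(4n)\rightarrow g^*\Omega_X\rightarrow
g^*\Omega_{\Lambda'}\rightarrow0,$$
whose first term is generated near $0$ by $df(\overline y)$.

The last term embeds in $\OO(-4)^n$. So a nonzero section $\sigma$ as
in (B) lies in the first term, and has order at most $4n$ at $0$. By
(\ref{f}) and (\ref{ell}), the value of $df(\overline y)$ on $\ell$ is
$\tau+O(\tau^2)$. Hence $\sigma(\ell)$ has order at most $4n+1<M$, and
(B) holds.

The frame can be chosen independently of $\kappa$. Then
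$\tilde g'(0)$ is the sum of $\kappa v_*$ and a vector independent of
$\kappa$. The section of $N_Z$ with value $v_*$ at $b$ has the form
(\ref{nu}), with three nonzero coefficients on the first edge. By
(\ref{rule}) its coefficients are nonzero on every edge, so it smooths
every node. Hence (A) holds for all but finitely many $\kappa$.
\cqfd

For $1\leq e\leq m$, put $m_e=\min(5e,4d-4)$. Choose a monomial
$P_e(p)$ of degree at most $d-1$ which equals $\tau^{m_e}$ on $g_1$.

\begin{lemm}
For large $A\in\C$, the point $(F,1)$ is regular, where
$$F=H+\sum_{e=1}^mr_eP_e(p)
+A\sum_{\nu=(i,j,\iota)}x_i^{2\iota+1}x_js_\nu\ \in\mathcal A.$$
\end{lemm}
{\bf Proof.} Along $g=g_1$ we have $dF=dx_0+\sum\tau^{m_e}dr_e$, so
$X=X_F$ is smooth along $g$. The fields $\partial_{x_0}$ and
$\partial_{r_e}$, multiplied by polynomials of degree at most $4$, are
sections of $g^*T_{\PP^{n+1}}$. Their images under $dF$ span
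$H^0(\PP^1,\OO(4d))$. Hence $H^1(g^*T_X)=0$. Moreover $\xi+\tau\xi'$
is a section of $g^*T_X$ whenever $\xi$ and $\xi'$ lie in the span of
the $\eta$-axes, the $s$-axes and the spare axes.

The spaces of pointed lines and of maps $g$ are thus smooth over the
space of polynomials. The differentials of their evaluations at the
marked point have images $\Pi_{L_j}$ and, for $g$, a subspace $\Pi_g$
containing the axes just listed. These subspaces are transverse, since
$\overline y$ is surjective on $\Pi_g$. So $\mathcal I^+$ is smooth
over the space of polynomials at our point. In its fiber, $o$ can move
in any direction of $\Pi_g\cap\ker\overline y$, and in particular
along the $s$-axes and the spare axes.

We now differentiate (\ref{equations}) in this fiber. Varying $g$ by
$\tau\xi'$, with $\xi'$ along the $\eta$-axes, changes
$\overline y(g'(0))$ arbitrarily and leaves the other equations
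unchanged.

Next move $o$ to $t\,\partial_{s_\nu}$, to first order in $t$, where
$\nu=(i,j,\iota)$. By (\ref{normal}), each line $L_h$ moves along the
field $\partial_{s_\nu}-x_h\partial_{s'_\nu}$. Write
$dF=\sum_ex_h^e\lambda_{h,e}(t)$ along the moved line. The forms
$\lambda_{h,e}(t)$ satisfy two linear relations
$\sum_ec_e\lambda_{h,e}(t)=0$, which we normalize by
$(c_2,c_4)=(1,0)$ and $(0,1)$. By (\ref{normal}), we can take the two
corresponding forms $\sum_ec_e\lambda_{h,e+1}(t)$ as
$\overline y_h(t)$.

To first order, the only contribution of the last sum in $F$ to all
the $\lambda_{h,e}(t)$ is to add $Atx_j$ to $\lambda_{i,2\iota+1}(t)$.
This does not affect the relations, as $c_3$ and $c_5$ vanish at
$t=0$. It adds $At$ to $\overline y_{i,\iota}(\tilde v_j)$, and
nothing to the other quantities
$\overline y_{i',\iota'}(\tilde v_{j'})$. So the Jacobian matrix of
these quantities with respect to the $s_\nu$ is $A\cdot{\rm Id}$ plus
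a matrix independent of $A$. It is invertible for large $A$.

Hence $\mathcal I$ is smooth over the space of polynomials at our
point. We have not used the two spare directions, so $o$ has rank at
least $2$ on the fiber.
\cqfd

\section{Concluding remarks and questions}
\subsection{Other intrinsic invariants}
Let $X$ be as in theorem \ref{main}. The forms
$\Phi_{X,an}\leq\Phi_X\leq\Psi_X$ of \cite{V1} all vanish, so the
comparison between $\Phi_X$ and $\Psi_X$ conjectured there holds for
$X$. The Oka property also gives interpolation by entire curves along
discrete sequences \cite{Fo}. Hence the Kobayashi pseudodistance of
$X$ is identically zero, and $X$ contains an entire curve which is
dense for the Euclidean topology.

\subsection{The range of the method}
Theorem \ref{criterion} applies to any smooth variety. The Calabi-Yau
condition enters it only through the degree $-2$ of the normal bundles
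of the $L_j$. In lemma \ref{trivial}, this degree is exactly
compensated by the two nodes on each component. It would be
interesting to verify the hypotheses on the other varieties studied in
\cite{V1}, such as anticanonical divisors in Fano manifolds.

The large dimension is needed because the rational curves of a
Calabi-Yau $n$-fold have $n-3$ expected parameters, while a special
configuration imposes several thousand conditions. Smaller
configurations would improve the bound, but they could not reach
threefolds, where no parameter is available.

\subsection{Elliptic curves}
The loop of proposition \ref{loop}, and even the configuration, depend
on $N$. So we obtain no algebraic family of elliptic curves, and the
proof does not decide whether $X$ is swept out by such curves. Nor
does it decide whether every smooth Calabi-Yau hypersurface of large
dimension is Oka. This does not follow formally from theorem
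\ref{main}, since the Oka property is not closed in smooth projective
families \cite{WZ}.

\end{document}
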